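\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\def\bbg{\mathbb{G}}
\def\bbm{\mathbb{M}}
\def\bbf{\mathbb{F}}
\def\bbk{\mathbb{K}}
\def\F{\mathfrak{F}}
\def\Lfr{\mathfrak{L}}
\def\gfr{\mathfrak{g}}
\def\hfr{\mathfrak{h}}
\def\lfr{\mathfrak{l}}
\def\mfr{\mathfrak{m}}
\def\nfr{\mathfrak{n}}
\def\cfr{\mathfrak{c}}
\def\tfr{\mathfrak{t}}
\def\zfr{\mathfrak{z}}
\def\pfr{\mathfrak{p}}
\def\ocal{\mathcal{O}}
\def\lcal{\mathcal{L}}
\def\pcal{\mathcal{P}}
\def\xcal{\mathcal{X}}
\def\vare{\varepsilon}
\def\ab{{\rm ab}}
\def\SL{{\rm SL}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cdim}{codim}

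\title{Counting lattices in positive characteristic:\\ the leading constant.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $G$ be a simply connected absolutely almost simple group of higher rank over a local field of characteristic $p\ge5$, whose center has order prime to $p$. We show that every lattice in $G$ has $x^{(1/8+o(1))\log_p x}$ congruence subgroups of index at most $x$. In types ${\rm G}_2$, ${\rm F}_4$ and ${\rm E}_8$, for large $p$, the same formula counts all lattices of covolume at most $x$, up to automorphisms of $G$. In every other type the lattices grow with a strictly larger exponent. Assuming the congruence subgroup property in type A, the excess over $1/8$ is $O(1/\log p)$ for large $p$.
\end{abstract}

\section{Introduction and statement of results.}
Let $K$ be a local field of characteristic $p\ge5$, let $\bbg_0$ be a simply connected absolutely almost simple $K$-group of $K$-rank at least $2$, and put $G=\bbg_0(K)$. Write $\rho_x(G)$ for the number of $\Aut(G)$-orbits of lattices of covolume at most $x$, and $s_x(\Gamma)$ for the number of subgroups of index at most $x$ in a group $\Gamma$. Salehi Golsefidy~\cite{SG} proved, under hypotheses recalled below, that $\log\rho_x(G)$ has order of magnitude $(\log x)^2$, and that so does $\log s_x(\Gamma)$ for each lattice $\Gamma$ in $G$. This confirmed a conjecture of Lubotzky. He asked whether either function is asymptotic to a constant multiple of $(\log x)^2$ \cite[Questions 5 and 6]{SG}.

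Let $z$ be the order of the center of the algebraic group, as a group scheme. {\em We assume throughout that $p\nmid z$.} This excludes only type ${\rm A}_{z-1}$ with $p\mid z$. Put
\[
\gamma_p=\frac1{8\log p},\qquad
\rho^-(G)=\liminf_{x\to\infty}\frac{\log\rho_x(G)}{(\log x)^2},\qquad
\rho^+(G)=\limsup_{x\to\infty}\frac{\log\rho_x(G)}{(\log x)^2}.
\]

\begin{thm}\label{t:lattices}
There are numbers $p_0$ and $C$, depending only on the absolute type of $\bbg_0$, such that the following hold.
\begin{itemize}
\item[(a)] We have $\rho^-(G)\ge\gamma_p$. If $z>1$, then $\rho^-(G)>\gamma_p$.
\item[(b)] Let $p\ge p_0$, and in type {\rm A} assume CSP. Then $\rho^+(G)\le(1+C/\log p)\gamma_p$.
\item[(c)] Let $p\ge p_0$ and $z=1$, so that the type is ${\rm G}_2$, ${\rm F}_4$ or ${\rm E}_8$. Then
\[
\lim_{x\to\infty}\frac{\log\rho_x(G)}{(\log x)^2}=\frac1{8\log p}.
\]
\end{itemize}
\end{thm}

\noindent
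For subgroup growth no lower bound on the rank is needed, and $p$ need not be large.

\begin{thm}\label{t:growth}
Let $k$ be a global function field of characteristic $p\ge5$, let $\bbg$ be a simply connected absolutely almost simple $k$-group with $p\nmid z$, and let $\Sigma$ be a non-empty set of places. If $\mathcal U$ is a compact open subgroup of the restricted product of the groups $\bbg(k_\pfr)$, $\pfr\in\Sigma$, then
\[
\lim_{x\to\infty}\frac{\log s_x(\mathcal U)}{(\log x)^2}=\frac1{8\log p}.
\]
\end{thm}

\begin{cor}\label{c:growth}
Every lattice $\Gamma$ in $G$ has $x^{(1/8+o(1))\log_px}$ congruence subgroups of index at most $x$. If CSP holds for $\Gamma$, then $\log s_x(\Gamma)\sim\gamma_p(\log x)^2$. This is the case whenever $\Gamma$ is non-uniform or $G$ is not of type {\rm A}.
\end{cor}

\noindent
Thus, for $p\ge p_0$, the sharp form $\log\rho_x(G)\sim\log s_x(\Gamma)$ of Lubotzky's conjecture holds for lattices $\Gamma$ with CSP if and only if $z=1$. The extra lattices for $z>1$ come from curves with many points. Towers of fields were first used to produce many lattices by Belolipetsky and Lubotzky~\cite{BeL}, in characteristic zero.
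\medskip

\noindent
Let us compare Theorem~\ref{t:growth} with what was known for a single place. Shalev~\cite{Sh} proved that a pro-$p$ group with subgroup growth at most $x^{c\log_px}$, $c<1/8$, is $p$-adic analytic. The lower bound in Theorem~\ref{t:growth} is his construction. Upper bounds of the shape $x^{c\log_px}$ go back to Lubotzky and Shalev~\cite{LSh}. Up to lower order terms, Barnea and Guralnick~\cite{BG} obtained $c=1/2$ for the first congruence subgroup of $\SL_2(\bbf_p[[t]])$. For other Chevalley groups, Ab\'ert, Nikolov and Szegedy~\cite{ANS} obtained $c=7/2$, which Capdeboscq, Kirkina and Rumynin~\cite{CKR} lowered to a value between $3/2$ and $5/2$. Theorem~\ref{t:growth} shows that the true value is $1/8$. In particular Shalev's constant is optimal for $p\ge5$, which was a question of Mann. (Subgroups of the Nottingham group have also been studied in connection with that question; see~\cite{BK}.)
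\medskip

\noindent
The upper bounds rest on two results of independent interest. The first says that the number of subgroups of any finite group is governed by its abelian sections.

\begin{thm}\label{t:finite}
For every $\vare>0$ there is $c_\vare$ such that, for every finite group $X$ and every $y\ge1$,
\[
s_y(X)\le2^{\vare L^2+c_\vare L}\,\max_{U\le X}\,s_{c_\vare y/[X:U]}(U^\ab),\qquad\text{where }L=\log_2|X|.
\]
\end{thm}

\noindent
The closest earlier result known to us is the count of subgroups of the symmetric group by Roney-Dougal and Tracey~\cite{RT}, where abelian subgroups also give the main term. Fixing a small set of elements which controls the commutators is an idea from Sims's enumeration of $p$-groups~\cite{Si}.

The second result is a sharp commutator inequality in loop algebras. It takes the place of \cite[Theorem 8]{SG}. The function $\nu$ is a normalized codimension; the terms are defined in Section~\ref{s:Lie}.

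\begin{thm}\label{t:Lie}
For any admissible subspaces $V_0$ and $V_1$ of a loop algebra,
\[
\nu([V_0,V_1])\le\nu(V_0)+\nu(V_1).
\]
\end{thm}

\noindent
We end with the hypotheses. The upper bound in~\cite{SG} assumes Weil's conjecture on Tamagawa numbers, the Margulis--Platonov conjecture and the congruence subgroup property. The first is now a theorem of Gaitsgory and Lurie~\cite{GL}, and we use it freely. A proof of the second has been announced in~\cite{OA}. We do not need it, because by CSP we mean that the congruence kernel is trivial. CSP is known except for anisotropic groups of type A; see \cite{PR} and \cite[Section 1]{SG}.

Three things are left open. We do not prove that $\rho^-(G)=\rho^+(G)$ when $z>1$. We do not treat (b) and (c) for $p<p_0$, and we have not computed $p_0$. Finally, we do not find the constant when $p\mid z$, although Remark~\ref{r:pz} shows that Theorem~\ref{t:growth} is false there.

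\subsection{Outline of the argument}
The upper bounds are proved in four steps.
\begin{itemize}
\item[1-] A lattice of covolume at most $x$ is visible in a quotient of order $x^{O(1)}$ of a maximal lattice.
\item[2-] By Theorem~\ref{t:finite}, it is enough to count subgroups of $\Delta^\ab$ for a single lattice $\Delta$.
\item[3-] By Theorem~\ref{t:Lie}, $|\Delta^\ab|$ is at most the covolume $p^a$ of $\Delta$, up to a bounded factor at each place in the level of $\Delta$.
\item[4-] This leaves about $p^{\kappa(a-\kappa)}$ subgroups of covolume $p^{a+\kappa}$, and $\kappa(a-\kappa)\le(a+\kappa)^2/8$.
\end{itemize}
Over a fixed field the level involves $o(\log x)$ places, so the bounded factors are harmless. When the field varies, the number of places can be of order $\log x$. The center then gives a real gain at each place, which proves (a). If the center is trivial, a strict form of Theorem~\ref{t:Lie} absorbs the bounded factors, which proves (c).

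\section{Notation, conventions and preliminaries.}
\subsection{General notation.}
Subgroups of profinite groups, including commutator subgroups, are closed, and $s_y=0$ for $y<1$. The letters $C$ and $p_0$ denote positive numbers which depend only on the absolute type and may change from line to line.

Let $\F$ be an algebraic closure of $\bbf_p$, let $\gfr$ be the Lie algebra of the simply connected $\F$-group of the given type, and put $d=\dim\gfr$. Since $p\ge5$ and $p\nmid z$, the algebra $\gfr$ is simple and the adjoint representation is irreducible. The normalized Killing form $B$ is non-degenerate. It is defined over $\bbf_p$ and invariant under all automorphisms, so it descends to every form of $\gfr$.

\subsection{Parahoric subgroups and their graded Lie algebras.}\label{ss:parahoric}
Let $F=\bbf_q((t))$ with $q=p^f$, and let $\bbg$ be a simply connected $F$-group of the given type. We give $\bbg(F)$ the Haar measure $\mu=|\det B(x_i,x_j)|^{1/2}|\omega|$, where $(x_i)$ is any basis of the Lie algebra and $\omega$ is the invariant form with $\omega(x_1,\dots,x_d)=1$. For a compact open subgroup $N$ put
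\[
m(N)=-\log_p\mu(N).
\]

Every compact subgroup lies in a parahoric subgroup $P$. Let $(P_r)_{r\ge0}$ be the Moy--Prasad filtration at the barycenter of the facet of $P$. Let $\lcal=\bigoplus_{r\in\mathbb R}\lcal_r$ be the graded algebra of the corresponding filtration of ${\rm Lie}(\bbg)$. We use the following standard facts \cite{MP,KP}. For split groups they can be read off from a Chevalley basis. The general case follows by descent, since $\bbg$ splits over a tame extension.
\begin{itemize}
\item[(P1)] $\lcal$ is a free $\bbf_q[t^{\pm1}]$-module of rank $d$ and inherits the form $B$. Over some $\F[t^{\pm1/e}]$ the pair $(\lcal,B)$ becomes isomorphic to the scalar extension of $(\gfr,B)$. Hence $\lfr=\lcal/(t-1)\lcal$ is an $\bbf_q$-form of $\gfr$. It is graded by $\mathbb R/\mathbb Z$, with $\lcal_0$ in degree zero.
\item[(P2)] $P/P_{0+}=\bbm(\bbf_q)$, where $\bbm$ is connected reductive with Lie algebra $\lcal_0$. The group $\bbm$ acts on $\lcal$ by graded $\bbf_q[t^{\pm1}]$-linear automorphisms, with kernel of order at most $z$. We have $\dim\bbm=d$ exactly when $P$ is hyper-special.
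\item[(P3)] For $r>0$ we have $P_r/P_{r+}\simeq\lcal_r$, compatibly with conjugation and commutators. For integers $j\ge1$, the group $P_j/P_{2j}$ is elementary abelian of order $q^{dj}$.
\item[(P4)] $B$ pairs $\lcal_r$ perfectly with $\lcal_{-r}$. So the dual of $\lcal_{\ge0}$ is $t^{-1}\lcal_{>0}$, and $\mu(P_{0+})=q^{-(d+\dim\bbm)/2}$.
\end{itemize}

\begin{lem}\label{l:small}
A hyper-special subgroup $P$ is perfect and has $m(P)\ge0$. Every other compact open subgroup $N$ has $m(N)\ge f/4$.
\end{lem}
\begin{proof}
Let $P$ be hyper-special. Then $\mu(P)=|\bbm(\bbf_q)|q^{-d}\le1$. The group $\bbm(\bbf_q)$ is quasi-simple and has no non-zero coinvariants on the layers $\lcal_r$, so $P$ is perfect. It contains a non-central image of $\SL_2(\bbf_q)$, so each of its non-trivial orbits has at least $(q-1)/2\ge q^{1/4}$ points. A proper open subgroup of $P$ either has proper image in $\bbm(\bbf_q)$ or cuts out a proper submodule of some layer. In both cases its index is at least $q^{1/4}$.

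Now let $P$ be a parahoric subgroup which is not hyper-special, and let $\zeta$ be the dimension of the connected center of $\bbm$. This torus acts on $\lfr$ with finite kernel, fixes $\lcal_0$ and preserves $B$. Hence $2\zeta\le d-\dim\bbm$. Since $|\bbm(\bbf_q)|\le(1+1/q)^\zeta q^{\dim\bbm}\le q^{\dim\bbm+\zeta/2}$, (P4) gives $\mu(P)\le q^{-(d-\dim\bbm)/4}\le q^{-1/4}$.
\end{proof}

\subsection{Lattices.}\label{ss:lattices}
Let $k$ be a global function field of genus $g_k$, with $q_k$ constants. Let $\pfr_0$ be a place with $k_{\pfr_0}=K$, and let $\bbg$ be a $k$-group which becomes $\bbg_0$ over $K$. Write $\mathbf Z$ for its center and $\overline\bbg$ for its adjoint group. For a compact open subgroup $U$ of the restricted product $\prod'_{\pfr\ne\pfr_0}\bbg(k_\pfr)$, put $\Lambda_U=\bbg(k)\cap U$, and define $m(U)$ by the product measure. By strong approximation $\Lambda_U$ is dense in $U$. CSP says that each subgroup of finite index in $\Lambda_U$ is again of this form.

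Rescaling the Haar measure of $G$ does not affect our results, so we use $\mu$. By the product formula and~\cite{GL},
\begin{equation}\label{e:covol}
v(\Lambda_U):=\log_p\vol(G/\Lambda_U)=d(g_k-1)\log_pq_k+m(U).
\end{equation}
We take three facts from~\cite{SG}.
\begin{itemize}
\item[(L1)] \cite[Section 4.1]{SG} Every maximal lattice is $\Gamma=N_G(\Lambda_\pcal)$ for some $(k,\pfr_0,\bbg)$ and some open product $\pcal=\prod_{\pfr\neq\pfr_0}P_\pfr$ of parahoric subgroups. It acts on $\bbg$ through elements of $\overline\bbg(k)$ which normalize every $P_\pfr$. The boundary map $\Gamma/\Lambda_\pcal\to H^1(k,\mathbf Z)$ has kernel of order at most $z$.
\item[(L2)] \cite[Theorem 2]{SG} Up to $\Aut(G)$, there are $x^{O(\log\log x)}$ maximal lattices of covolume at most $x$.
\item[(L3)] (Margulis, Prasad; see \cite[Section 4.9]{SG}.) If an automorphism of $G$ maps $\Lambda_U$ onto $\Lambda_{U'}$, then it is the composite of an automorphism $\sigma$ of $k$ and a $k$-isomorphism ${}^\sigma\bbg\to\bbg$.
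\end{itemize}

\section{Counting subgroups of finite groups.}
\subsection{Reduction to abelian sections.}
For finite groups $R\le W$, let $\Pr(R,W)$ be the probability that a random element of $R$ commutes with a random element of $W$. We quote three theorems.
\begin{itemize}
\item (Schlichting; Bergman--Lenstra~\cite{BL}.) If $J\le H$ and $[J:J\cap J^h]\le\beta$ for all $h\in H$, then there is $N\lhd H$ such that $[J:J\cap N]$ and $[N:J\cap N]$ are bounded in terms of $\beta$.
\item (P.~M.~Neumann~\cite{Ne}.) If $\Pr(W,W)\ge\eta$, then $W$ has a subgroup $W'$ such that $[W:W']$ and $|[W',W']|$ are bounded in terms of $\eta$.
\item (Detomi--Shumyatsky~\cite[Proposition 1.2]{DS}.) If $\Pr(R,W)\ge\eta$, then there are $T\lhd W$ and $R_1\le R$ such that $[W:T]$, $[R:R_1]$ and $|[T,R_1]|$ are bounded in terms of $\eta$.
\end{itemize}

\begin{lem}\label{l:commuting}
Let $Q$ be a finite group in which, for every $j\ge1$, each $j$-generated subgroup has order at most $\beta^j$. Then $\Pr(Q,Q)$ is at least a positive number depending only on $\beta$.
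\end{lem}
\begin{proof}
Fix $j$ with $(j-1)!>\beta^j$. Let $S$ be the set of elements with at most $2j^2\beta^j$ conjugates. It is enough to show that $|S|\ge|Q|/2j$, so suppose otherwise.

Suppose that $1\le i<j$ and that $h_1,\dots,h_i$ satisfy $h_a^{-1}h_b\notin S$ for $a\ne b$. Put $Q_i=\langle h_1,\dots,h_i\rangle$ and choose $h\in Q$ at random. The probability that some $h_a^{-1}h$ lies in $S$ is less than $1/2$. For $a\ne b$, the probability that $h^{-1}h_a^{-1}h_bh\in Q_i$ is at most $1/2j^2$. So some $h=h_{i+1}$ avoids all these events. The cosets $h_ahQ_i$ are then distinct, so $[Q_{i+1}:Q_i]\ge i$. Starting from any $h_1$, we reach $|Q_j|\ge(j-1)!$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
Fix $c\ge2/\vare$. In this proof, bounds and implied constants depend only on $c$. Call two subgroups {\em close} if their intersection has bounded index in both. Every section of $X$ is generated by at most $L$ elements, so it has $2^{O(L)}$ subgroups of bounded index. An overgroup of bounded index is obtained by adding boundedly many elements. Hence each subgroup of $X$ is close to $2^{O(L)}$ others.

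Let $H\le X$. Choose $J\le H$ to maximize $\log_2|J|-c\,{\rm rk}(J)$, where ${\rm rk}$ is the least number of generators. Then ${\rm rk}(J)\le L/c$, and
\[
[\langle J,h_1,\dots,h_j\rangle:J]\le2^{cj}\qquad\text{for all }h_1,\dots,h_j\in H.
\]
In particular $[J:J\cap J^h]\le[\langle J,h\rangle:J^h]\le2^c$, so $J$ is close to some $N\lhd H$. A $j$-generated subgroup of $H/N$ has order at most $2^{cj}[J:J\cap N]$. By Lemma~\ref{l:commuting} and Neumann's theorem, $H$ has a subgroup $H_1\supseteq N$ of bounded index such that $N_1=[H_1,H_1]N$ is close to $N$, and hence to $J$. As $H$ varies, there are at most $2^{L^2/c+O(L)}$ possibilities for $N_1$.

The group $R=H_1/N_1$ is an abelian subgroup of $W=N_X(N_1)/N_1$. As long as some element of $R$ has more than $2^c$ conjugates in $W$, replace $W$ by the centralizer of that element. This stops after at most $L/c$ steps. So, given $N_1$, there are at most $2^{L^2/c+O(L)}$ possibilities for the final group $W$. It contains $R$, and $\Pr(R,W)\ge2^{-c}$.

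Take $T$ and $R_1$ from the theorem of Detomi and Shumyatsky. Put $R_2=R_1\cap T$ and $D=[T,R_2]$. Then $D$ is a normal subgroup of $T$ of bounded order. Given $W$, there are $2^{O(L)}$ possibilities for $(T,D)$. Let $U$ and $H'$ be the preimages in $N_X(N_1)$ of the center of $T/D$ and of $R_2D/D$, respectively. Then
\[
[U,U]\le H'\le U,
\]
and $H'$ is close to $H$. Thus $U$ belongs to a family of $2^{2L^2/c+O(L)}$ subgroups. If $[X:H]\le y$, then $H'$ corresponds to a subgroup of $U^\ab$ of index $O(y/[X:U])$. Finally, $H'$ leaves $2^{O(L)}$ possibilities for $H$.
\end{proof}

\subsection{Abelian groups.}
Let $a,b\ge0$. We call a finite abelian group $E$ {\em $(a,b)$-bounded} if
\[
|E/eE|\le\exp(b)\min(e,p)^a\qquad\text{for all integers }e\ge1.
\]
This property passes to quotients, and the parameters add in extensions. A $p$-group of order $p^a$ is $(a,0)$-bounded, and any $E$ is $(0,\log|E|)$-bounded.

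\begin{lem}\label{l:abelian}
Let $E$ be $(a,b)$-bounded, let $\kappa\ge0$, and put $a'=a+b/\log p$. Then
\[
\log s_{p^\kappa}(E)\le\tfrac18(a'+\kappa)^2\log p+b(a+2b)+3a'\log p.
\]
\end{lem}
\begin{proof}
We may assume $E\neq0$. For a prime power $\lambda=\ell^i$ put $w_\lambda=\log\ell$ and $r_\lambda=\dim_{\bbf_\ell}\ell^{i-1}E/\ell^iE$. We consider only those $\lambda$ with $r_\lambda>0$. We have $\sum w_\lambda r_\lambda=\log|E|\le a'\log p$.

By Birkhoff's formula (see~\cite{Bu}), the number of subgroups whose quotient has invariants $u_\lambda r_\lambda$, with $0\le u_\lambda\le1$, is at most
\[
\prod_\lambda4\exp\bigl(w_\lambda r_\lambda^2u_\lambda(1-u_\lambda)\bigr).
\]
The factors $4$ and the number of choices of $(u_\lambda)$ together contribute at most $|E|^3$.

Take $e$ to be the least common multiple of the $\lambda$ with $r_\lambda>a$. The hypothesis gives $\sum w_\lambda\max(r_\lambda-a,0)\le b$, and so $r_\lambda\le a+2b$. Therefore
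\[
\sum w_\lambda r_\lambda^2u_\lambda(1-u_\lambda)\le a\sum w_\lambda r_\lambda u_\lambda(1-u_\lambda)+b(a+2b).
\]
Write $\sum w_\lambda r_\lambda u_\lambda=\kappa'\log p$, so that $\kappa'\le\min(\kappa,a')$. By concavity of $u(1-u)$, the sum on the right is at most $\kappa'(1-\kappa'/a')\log p$. It remains to note that $a\le a'$ and that $8\kappa'(a'-\kappa')=(a'+\kappa')^2-(a'-3\kappa')^2$.
\end{proof}

\section{Commutators in loop algebras.}\label{s:Lie}
Put $\bbk=\F((t))$ and $\ocal=\F[[t]]$. By a {\em loop algebra} we mean a $\bbk$-form $(\Lfr,B)$ of $(\gfr,B)$. An $\F$-subspace of $\Lfr$ is {\em admissible} if it lies between two $\ocal$-lattices. For an $\ocal$-lattice $L$ with basis $(x_i)$ put
\[
\nu(L)=\tfrac12\,{\rm val}\det B(x_i,x_j).
\]
Extend $\nu$ to admissible subspaces by the rule $\nu(V')=\nu(V)+\dim_\F V/V'$ for $V'\subseteq V$. If $\Lfr=\gfr\otimes\bbk$, then $\nu$ is the codimension relative to $\gfr\otimes\ocal$. Since $\Lfr$ is perfect, the bracket of two admissible subspaces is admissible.

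\subsection{The main inequality.}
\begin{lem}\label{l:lattice}
If $L_0,L_1,L_2$ are $\ocal$-lattices and $[L_0,L_1]\subseteq L_2$, then $\nu(L_2)\le\nu(L_0)+\nu(L_1)$.
\end{lem}
\begin{proof}
View the bracket as a tensor $\tau\in\gfr^*\otimes\gfr^*\otimes\gfr$, and let $\SL(\gfr)^3$ act on the three factors. If $\tau$ were unstable, its stabilizer would lie in a proper parabolic subgroup, by Kempf's theorem~\cite[Corollary 3.5]{Ke}. This is impossible, since the stabilizer contains the diagonal copy of the adjoint group, which is irreducible on each factor. So there is a homogeneous invariant polynomial $\Pi$ over $\F$, of positive degree, with $\Pi(\tau)\ne0$.

Identify $(\Lfr,B)$ with $(\gfr,B)$ over an algebraic closure of $\bbk$. Let $g_i$ carry a fixed basis of $\gfr$ to a basis of $L_i$, so that ${\rm val}\det g_i=\nu(L_i)$. The tensor $\tau'=g_2^{-1}\tau(g_0\,\cdot\,,g_1\,\cdot\,)$ has integral coordinates. Writing each $g_i$ as a scalar times a matrix of determinant one, we get
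\[
0\le{\rm val}\,\Pi(\tau')=\frac{\deg\Pi}d\bigl(\nu(L_0)+\nu(L_1)-\nu(L_2)\bigr).\qedhere
\]
\end{proof}

\begin{lem}\label{l:linear}
Let $\xcal$ be a bounded set of $\bbk$-linear endomorphisms of $\Lfr$ which contains $\ad V_0$ for some admissible $V_0$. For admissible $V$ put $\xcal V=\sum_{\xi\in\xcal}\xi V$ and $\partial(V)=\nu(\xcal V)-\nu(V)$. Then for each $V$ there is an $\ocal$-lattice $L$ with $\partial(L)\ge\partial(V)$. If $\xcal V\subseteq V$, we can also arrange that $\xcal L\subseteq L$.
\end{lem}
\begin{proof}
Fix two $\ocal$-lattices which enclose $V$, and consider all subspaces between them. In the second case consider only the $\xcal$-stable ones. On this family $\partial$ takes finitely many values. Since $\xcal(V'+V'')=\xcal V'+\xcal V''$ and $\xcal(V'\cap V'')\subseteq\xcal V'\cap\xcal V''$, we have
\[
\partial(V'+V'')+\partial(V'\cap V'')\ge\partial(V')+\partial(V'').
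\]
So the subspaces which maximize $\partial$ are closed under sums, and there is a largest one, $L$. Multiplication by a unit of $\ocal$ preserves the family and the function $\partial$, so it preserves $L$. The units span $\ocal$, so $L$ is an $\ocal$-lattice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Lie}]
Apply Lemma~\ref{l:linear} with $\xcal=\ad V_0$ and $V=V_1$. We have $\xcal L=[\ocal V_0,L]$. So Lemma~\ref{l:lattice} gives $\partial(V_1)\le\partial(L)\le\nu(\ocal V_0)\le\nu(V_0)$.
\end{proof}

\noindent
In particular, every admissible subalgebra $\hfr$ satisfies
\begin{equation}\label{e:ab}
\dim\hfr/[\hfr,\hfr]\le\nu(\hfr).
\end{equation}

\begin{remark}
For subspaces $V_0,V_1$ of $\gfr$, apply Lemma~\ref{l:lattice} to the preimages of $V_0$, $V_1$ and $[V_0,V_1]$ in $\gfr\otimes\ocal$. This gives $\cdim[V_0,V_1]\le\cdim V_0+\cdim V_1$. The argument works over any algebraically closed field for which the adjoint representation is irreducible. This inequality was proved in rank two, and conjectured in general, in~\cite{CKR}.
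\end{remark}

\subsection{A strict inequality.}
\begin{prop}\label{p:strict}
Let $\gfr$ have rank at least $2$, and let $p\ge p_0$. Let $s$ be a non-trivial semisimple element of the adjoint group of $\gfr$, and let $\hfr$ be an $s$-stable admissible subalgebra of $\gfr\otimes\bbk$. Then
\[
\dim\hfr/\bigl([\hfr,\hfr]+(s-1)\hfr\bigr)\le\max(0,\nu(\hfr)-1).
\]
\end{prop}
\begin{proof}
Put $L_0=\ocal\hfr$. By Lemma~\ref{l:linear} with $\xcal=\ad\hfr\cup\{s-1\}$, it is enough to show that $\dim L_1/L_2\le\max(0,\nu(L_0)-1)$ whenever three $\ocal$-lattices satisfy
\begin{equation}\label{e:triple}
[L_0,L_0]\subseteq L_0,\qquad[L_0,L_1]+(s-1)L_1\subseteq L_2\subseteq L_1.
\end{equation}
Choose a maximal torus containing $s$, with Lie algebra $\tfr$, root system $\Phi$, root vectors $e_\alpha$ and coroots $h_\alpha$. Filter $\gfr\otimes\bbk$ by the weights of a cocharacter which takes distinct values on $\Phi\cup\{0\}$. Replacing each $L_i$ by its associated graded lattice preserves $\nu$ and~\eqref{e:triple}. So we may assume that
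\[
L_i=(L_i\cap\tfr_\bbk)\oplus\bigoplus_{\alpha\in\Phi}t^{f_i(\alpha)}\ocal e_\alpha.
\]
Since $L_0$ preserves a lattice, the roots are integral on $L_0\cap\tfr_\bbk$. Hence $L_0\cap\tfr_\bbk\subseteq\tfr\otimes\ocal$. Put $\phi(\alpha)=f_0(\alpha)+f_0(-\alpha)$. Then $t^{\phi(\alpha)}h_\alpha\in L_0$, so $\phi(\alpha)\ge0$.

Let $\Psi$ be any closed symmetric subsystem such that $f_1=f_2$ outside $\Psi$. Put $\cfr=\tfr\oplus\bigoplus_{\alpha\in\Psi}\F e_\alpha$ and $M_i=L_i\cap\cfr_\bbk$, so that $L_1/L_2=M_1/M_2$. For large $p$, the algebra $\cfr$ is the orthogonal direct sum of its center $\zfr$ and its derived algebra $\cfr'$. Let $\pi$ and $\pi'$ be the two projections. On each of these spaces, $\nu$ will denote codimension relative to its $\ocal$-points. For large $p$, Lemma~\ref{l:lattice} applies to the simple factors of $\cfr'$. Filtering by ideals and adding, we see that it holds for $\cfr'$. Hence
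\begin{equation}\label{e:derived}
\nu(M_2\cap\cfr'_\bbk)\le\nu(\pi'M_0)+\nu(\pi'M_1).
\end{equation}
Choose roots $\alpha_1,\dots,\alpha_u$ which restrict to a basis of $\zfr^*$. Then the vectors $\pi h_{\alpha_i}$ form a basis of $\zfr$. Since $[L_0,[L_0,L_1]]\subseteq L_2$, the map $h\mapsto\sum_it^{\phi(\alpha_i)}\alpha_i(h)\,\pi h_{\alpha_i}$ sends $M_1\cap\zfr_\bbk$ into $\pi M_2$. Taking its determinant, we get
\begin{equation}\label{e:center}
\nu(\pi M_2)\le\nu(M_1\cap\zfr_\bbk)+\sum_i\phi(\alpha_i).
\end{equation}
Add \eqref{e:derived} and \eqref{e:center}, and use $\nu(M_0\cap\zfr_\bbk)\ge0$. This gives
\begin{equation}\label{e:gain}
\dim L_1/L_2\le\nu(\pi'M_0)+\sum_i\phi(\alpha_i)\le\nu(L_0)-\sum_\beta\phi(\beta),
\end{equation}
where $\beta$ runs over the positive roots outside $\Psi\cup\{\pm\alpha_1,\dots,\pm\alpha_u\}$.

For any root $\beta$, the set $\Phi\setminus\{\pm\beta\}$ spans $\tfr^*$, so the $\alpha_i$ can be chosen to avoid $\pm\beta$. Thus we are done if $\phi(\beta)\ge1$ for some $\beta\notin\Psi$.

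Apply this first to $\Psi=\{\alpha:\alpha(s)=1\}$. We may then assume that $\phi$ vanishes outside $\Psi$, so that $h_\beta\in L_0$ for all $\beta\notin\Psi$. The rational span of $\Phi\setminus\Psi$ is non-zero and stable under the Weyl group. So for large $p$ these $h_\beta$ span $\tfr$. It follows that $\tfr\subseteq L_0$, and hence $f_1=f_2$ on all of $\Phi$. We may now take $\Psi=\emptyset$. Either we are done as before, or $\phi=0$, in which case the first inequality in~\eqref{e:gain} gives $L_1=L_2$.
\end{proof}

\section{Abelian quotients of compact open subgroups.}
\subsection{The local estimate.}
We use the notation of Section~\ref{ss:parahoric}.

\begin{thm}\label{t:local}
Let $N$ be a compact open subgroup of $\bbg(F)$, and put $m=m(N)$.
\begin{itemize}
\item[(i)] The $p$-part of $N^\ab$ has order at most $Cp^m$. The prime-to-$p$ part has order at most $q^d$ and is generated by at most $C$ elements.
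\item[(ii)] If $p\ge p_0$, then $N^\ab$ is $(m,C)$-bounded.
\item[(iii)] If $p\ge p_0$ and $z=1$, then either $N^\ab$ is $(m,0)$-bounded, or $m\ge1/4$ and $N^\ab$ is $(m-1/4,C)$-bounded.
\end{itemize}
\end{thm}
\begin{proof}
{\em The finite quotient.} Let $P$ be minimal among the parahoric subgroups containing $N$. Put $N^+=N\cap P_{0+}$ and $X=N/N^+\le\bbm(\bbf_q)$. By minimality, $X$ lies in no proper parabolic $\bbf_q$-subgroup of $\bbm$. By the Borel--Tits theorem~\cite{BT}, it has no non-trivial normal $p$-subgroup.

Fix a faithful representation of $\bbm$ over $\F$ of dimension at most $C$. By Larsen and Pink~\cite[Theorem 0.2]{LP}, there are normal subgroups $A\le X_1$ of $X$ such that $[X:X_1]\le C$, the group $A$ is abelian of order prime to $p$, and $X_1/A$ is a product of non-abelian simple groups. Since $X$ permutes the weight spaces of $A$, the centralizer of $A$ has index at most $C$. So we may assume that $A$ is central in $X_1$. The image of $A$ in $X^\ab$ has index at most $C$.

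For $Y\le X$, let $I_Y\subseteq{\rm End}(\lfr)$ be the $\bbf_q$-span of the operators $y-1$, $y\in Y$. It is an associative algebra of operators of degree zero. Therefore
\[
\mfr_Y=\{w\in\lfr:\ad w\in I_Y\}
\]
is a subalgebra of $\lcal_0$. The reduced algebraic group $\mathbb Y=\Aut(\lfr)\cap(1+I_Y)$ is cut out of ${\rm GL}(\lfr)$ by equations of degree at most two. By B\'ezout's theorem it has at most $2^{d^2}$ components. The identity component of $\Aut(\lfr)$ is the adjoint group~\cite{St}, whose Lie algebra is $\ad\lfr$. So $\dim\mathbb Y\le\dim\mfr_Y$. A connected linear group of dimension $j$ has at most $(q+1)^j$ points over $\bbf_q$. With (P2) this gives
\begin{equation}\label{e:envelope}
|Y|\le Cq^{\dim\mfr_Y}.
\end{equation}
Put $\mfr=\mfr_{X_1}$ and $\delta=\dim\mfr_A$. For $Y=A$ the group $\mathbb Y$ is diagonalizable, so $A$ has at most $Ce^\delta$ elements of order dividing $e$. Hence
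\begin{equation}\label{e:Xab}
|X^\ab/eX^\ab|\le C\min(e,q)^\delta\le C\min(e,p)^{f\delta}.
\end{equation}
As $|X|\le q^d$, this proves the second sentence of (i).
\medskip

\noindent
{\em The pro-$p$ part.} Let $\nfr'\subseteq\nfr\subseteq\lcal_{>0}$ be the graded $\bbf_p$-subalgebras attached to $[N,N^+]$ and $N^+$. Then $\nfr'$ contains $[\nfr,\nfr]$ and $(y-1)\nfr$ for all $y\in X$.

The algebra $\lcal\otimes_{\bbf_p}\F$ is the direct sum of $f$ ideals, one for each embedding $\bbf_q\to\F$, and each of them is $X$-stable. Let $\nfr_i$ consist of the $i$-th components of those elements of $\nfr\otimes\F$ whose earlier components vanish. Define $\nfr_i'$ in the same way, and put $w_i=\dim\nfr_i/\nfr_i'$. Then
\[
|N^+/[N,N^+]|=p^{\sum w_i},\qquad[\nfr_i,\nfr_i]\subseteq\nfr_i',\qquad(y-1)\nfr_i\subseteq\nfr_i'\quad(y\in X).
\]
Let $\mfr_i$ be the scalar extension of $\mfr$ along the $i$-th embedding. Since $\nfr_i'$ is an $\F$-subspace, the last inclusion implies $[\mfr_i,\nfr_i]\subseteq\nfr_i'$. So the completion $\hfr_i$ of $\mfr_i\oplus\nfr_i$ is an $X$-stable admissible subalgebra of a loop algebra. Its derived algebra lies in the completion of $[\mfr_i,\mfr_i]\oplus\nfr_i'$. By~\eqref{e:ab},
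\begin{equation}\label{e:wi}
w_i+\dim\mfr/[\mfr,\mfr]\le\nu(\hfr_i).
\end{equation}
On the other hand, (P4) and~\eqref{e:envelope} give
\begin{equation}\label{e:sum}
\sum_i\nu(\hfr_i)=m(N^+)-f\dim\mfr=m+\log_p|X|-f\dim\mfr\le m+\log_pC.
\end{equation}
The $p$-part of $X^\ab$ has order at most $C$, so (i) follows.
\medskip

\noindent
{\em Proof of} (ii). Let $p>d$ and $w\in\mfr_A\cap[\mfr,\mfr]$. The operator $\ad w$ is semisimple and commutes with $\ad\mfr$. It has trace zero on each of its eigenspaces, so $w=0$. Thus $\delta\le\dim\mfr/[\mfr,\mfr]$. By~\eqref{e:Xab}, the group $N^\ab$ is $(a,C)$-bounded with $a=\sum_i(w_i+\delta)$. By \eqref{e:wi} and~\eqref{e:sum} we have $a\le m+\log_pC$, which proves (ii).
\medskip

\noindent
{\em Proof of} (iii). If $X=1$, then $\mfr=0$ and $|N^\ab|\le p^m$, by \eqref{e:wi} and the equalities in~\eqref{e:sum}. If $N$ is hyper-special, then $N^\ab=1$. So assume that $X\ne1$ and $m\ge1/4$. Choose $s\in X\setminus\{1\}$ of order prime to $p$, with $s\in A$ if $A\ne1$. Then either $s$ acts trivially on $\mfr$, or $\delta=0$. In both cases
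\[
w_i+\delta\le\dim\hfr_i/\bigl([\hfr_i,\hfr_i]+(s-1)\hfr_i\bigr).
\]
Groups of type ${\rm G}_2$, ${\rm F}_4$ and ${\rm E}_8$ over $F$ are split. So the loop algebra is $\gfr\otimes\bbk$, and a maximal torus of $\bbm$ acts on it as a maximal torus of the adjoint group of $\gfr$. After conjugating in $\bbm(\F)$, we may assume that $s$ lies in this torus. The numbers $\nu(\hfr_i)$ are non-negative by~\eqref{e:wi}. Hence Proposition~\ref{p:strict} gives, for large $p$,
\[
a\le\sum_i\max(0,\nu(\hfr_i)-1)\le\max(0,m+\log_pC-1)\le m-1/4.\qedhere
\]
\end{proof}

\subsection{Products over several places.}\label{ss:products}
\begin{lem}\label{l:level}
Let $N$ and $N'$ be open subgroups of a parahoric subgroup $P$, with $[P:N][P:N']=q^c$. Then $[N,N']\supseteq P_r$ for every $r>c+1$.
\end{lem}
\begin{proof}
Let $\nfr,\nfr'\subseteq\lcal_{>0}$ be the graded algebras of $N\cap P_{0+}$ and $N'\cap P_{0+}$. Their $\bbf_p$-codimensions add up to at most $fc$. It is enough to show that $\lcal_r\subseteq[\nfr,\nfr']$ for all $r>c+1$.

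Suppose that a non-zero $\bbf_p$-linear functional $\xi$ on $\lcal_r$ kills $\lcal_r\cap[\nfr,\nfr']$. Since $\lcal$ is perfect and the bracket is $t$-linear, there is $r_0\in(0,1]$ such that the pairing $\xi([\cdot,\cdot])$ is non-zero on $\lcal_{r_0+i}\times\lcal_{r-r_0-i}$ for every integer $i$. This pairing is the trace of an $\bbf_q$-bilinear form, so its rank is at least $f$. Each $i$ for which both degrees are positive therefore contributes at least $f$ to the sum of the two codimensions. There are at least $r-1$ such $i$, so $r\le c+1$.
\end{proof}

Now let $\bbg$ be defined over a global function field $k$, and let $\pcal=\prod_{\pfr\in\Sigma}P_\pfr$ be an open product of parahoric subgroups. Write $q_\pfr=p^{f_\pfr}$ for the size of the residue field at $\pfr$.

Let $U\le\pcal$ be open. Choose a finite ordered set of places such that $U$ contains the product of the remaining factors. For $\pfr$ in this set, let $N_\pfr$ consist of the $\pfr$-components of those elements of $U$ which are trivial at all earlier places. Elsewhere put $N_\pfr=P_\pfr$. Then $m(U)=\sum m(N_\pfr)$. Let $S(U)$ be the set of places at which $N_\pfr$ is not hyper-special.

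\begin{lem}\label{l:global}
In this setting the following hold.
\begin{itemize}
\item[1-] $\sum_{\pfr\in S(U)}f_\pfr\le4m(U)$.
\item[2-] $U^\ab$ has a filtration whose factors are quotients of the groups $N_\pfr^\ab$, one for each $\pfr\in S(U)$.
\item[3-] There is an effective divisor $D=\sum r_\pfr\pfr$ with $\sum r_\pfr f_\pfr\le18m(U)$ such that $U$ contains $\pcal_D=\prod(P_\pfr)_{r_\pfr}$. Moreover $[\pcal:\pcal_D]\le p^{Cm(U)}$.
\end{itemize}
\end{lem}
\begin{proof}
The first two parts follow from Lemma~\ref{l:small}. For the third, define $N'_\pfr$ and $S'(U)$ using the reverse order. If one element is trivial before $\pfr$ and another is trivial after $\pfr$, their commutator is supported at $\pfr$. Hence $U\supseteq[N_\pfr,N'_\pfr]$.

Outside $S(U)\cup S'(U)$ this commutator subgroup is $P_\pfr$, and we put $r_\pfr=0$. At the other places, Lemma~\ref{l:level} allows us to take an integer $r_\pfr$ with $r_\pfr f_\pfr\le m(N_\pfr)+m(N'_\pfr)+2f_\pfr$. Now sum over $\pfr$, and use $[P:P_r]\le q^{d(r+1)}$.
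\end{proof}

\section{Counting subgroups and lattices.}
From now on $n=\log_px$, so that $\gamma_p(\log x)^2=\frac18n^2\log p$. We shall use that $\bbf_p^a$ has at least $p^{\kappa(a-\kappa)}$ subspaces of codimension $\kappa$. We shall also use that $k$ has at most $4q_k^{2g_k+y}$ effective divisors of degree at most $y$ \cite[Section 4.6]{SG}.

\subsection{Subgroup growth.}
\begin{proof}[Proof of Theorem~\ref{t:growth} and Corollary~\ref{c:growth}]
If $Y'$ has index $c$ in $Y$, then $s_x(Y')\le s_{cx}(Y)$ and $s_x(Y)\le(cx)^cs_x(Y')$. The same holds for congruence subgroups. So the assertions depend only on the commensurability class. By arithmeticity and strong approximation, the corollary follows from the theorem. In the theorem we may take $\mathcal U=\pcal$.

For the lower bound, fix $\pfr\in\Sigma$ and choose $j$ with $a:=djf_\pfr=3n/4+O(1)$. The group $\pcal_{j\pfr}$ has index $p^{a+O(1)}$ and maps onto $\bbf_p^a$. The subspaces of codimension $n/4-O(1)$ give $p^{n^2/8-O(n)}$ subgroups of index at most $x$.

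For the upper bound, Lemma~\ref{l:global} shows that every subgroup of index at most $x$ contains one of $x^{O(1)}$ normal subgroups $\pcal_D$, each of index $x^{O(1)}$. Applying Theorem~\ref{t:finite} to the quotients, we get
\[
\log s_x(\pcal)\le O(\vare n^2)+O_\vare(n)+\max_U\log s_{p^\kappa}(U^\ab),
\]
where $U$ is open and $0\le\kappa=n-m(U)+O_\vare(1)$. The places in $S(U)$ have total degree $O(n)$, and $k$ has finitely many places of each degree. So $|S(U)|=o(n)$, uniformly in $U$.

By Lemma~\ref{l:global} and Theorem~\ref{t:local}(i), the prime-to-$p$ part of $U^\ab$ has order $x^{O(1)}$ and is generated by $o(n)$ elements. So it has $\exp(o(n^2))$ subgroups. The $p$-part has order at most $p^{m(U)+o(n)}$. By Lemma~\ref{l:abelian} it has at most $p^{n^2/8+o(n^2)}$ subgroups of index at most $p^\kappa$. Let $n\to\infty$, and then $\vare\to0$.
\end{proof}

\begin{remark}\label{r:pz}
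The hypothesis $p\nmid z$ cannot be dropped. Let $P=\SL_z(\bbf_q[[t]])$ with $p\mid z$, and let $p\mid j$. Let $U$ consist of the matrices which are congruent modulo $t^j$ to a scalar in $1+t^{j/p}\bbf_q[[t]]$. All these scalars occur, so $[P:U]=q^{(d-1+1/p)j+O(1)}$. The group $U/P_{2j}$ is abelian and contains $P_j/P_{2j}$, so it maps onto $\bbf_p^{dfj}$. Counting subspaces as above gives $\liminf\log s_x(P)/(\log x)^2>\gamma_p$.
\end{remark}

\subsection{An upper bound on the number of lattices.}
\begin{proof}[Proof of Theorem~\ref{t:lattices}(b) and (c)]
By (L2), it is enough to bound, uniformly, the number of lattices $H$ with $v(H)\le n$ inside one maximal lattice $\Gamma$. Let $\Lambda=\Lambda_\pcal$ be as in (L1). Terms $O(1)$ may depend on $G$ and on the number $\vare$ below, but not on $\Gamma$. Since $q_k$ is at most the size of the residue field of $K$, formula~\eqref{e:covol} gives
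\begin{equation}\label{e:vlower}
v(\Lambda_U)\ge g_k\log_pq_k+m(U)-O(1).
\end{equation}

We first bound $[\Gamma:\Lambda]$. Let $S=S(\pcal)\cup\{\pfr_0\}$. Outside $S$, the normalizer of $P_\pfr$ in $\overline\bbg(k_\pfr)$ is hyper-special. So $\mathbf Z$, and the classes in $H^1(k,\mathbf Z)$ coming from $\Gamma$, are unramified outside $S$. They are tamely ramified, because $p\ge5$ and $p\nmid z$. The tame fundamental group of the complement of $S$ is generated by $2g_k+\deg S+1$ elements. By Lemma~\ref{l:global} and~\eqref{e:vlower},
\[
\log[\Gamma:\Lambda]\le(2g_k+\deg S+2)\log z\le4v(\Lambda)\log z+O(1).
\]
We also have $v(\Lambda)\le n+\log_p[\Gamma:\Lambda]$. So, for $p\ge z^8$,
\begin{equation}\label{e:index}
v(\Lambda)\le2n+O(1),\qquad\log[\Gamma:\Lambda]\le8n\log z+O(1).
\end{equation}

By CSP, the intersection $H\cap\Lambda$ is of the form $\Lambda_{U_H}$, and $m(U_H)\le2n+O(1)$. By Lemma~\ref{l:global}, $H$ contains one of $x^{O(1)}$ groups $\Lambda_{\pcal_D}$. Each of them has index $x^{O(1)}$ in $\Gamma$. Each is normal in $\Gamma$, because the filtrations are taken at barycenters.

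Apply Theorem~\ref{t:finite} to $\Gamma/\Lambda_{\pcal_D}$. Up to a factor $\exp(O(\vare n^2)+O_\vare(n))$, it remains to bound $s_{p^\kappa}(E)$. Here $E=(\Delta/\Lambda_{\pcal_D})^\ab$ for some $\Lambda_{\pcal_D}\le\Delta\le\Gamma$, and $0\le\kappa=n-v(\Delta)+O(1)$. Write $\Delta\cap\Lambda=\Lambda_U$. Then $E$ has a subgroup of index at most $[\Gamma:\Lambda]$ which is a quotient of $U^\ab$. By~\eqref{e:vlower},
\begin{equation}\label{e:budget}
m(U)+\kappa\le n+\log_p[\Gamma:\Lambda]+O(1).
\end{equation}

By Theorem~\ref{t:local}(ii), Lemma~\ref{l:global} and~\eqref{e:index}, the group $E$ is $(m(U),b)$-bounded with
\[
b=C|S(U)|+\log[\Gamma:\Lambda]\le Cn+O(1).
\]
Lemma~\ref{l:abelian} and~\eqref{e:budget} now give
\[
\log s_{p^\kappa}(E)\le\tfrac18(1+C/\log p)^2n^2\log p+Cn^2+O(n).
\]
This proves (b).

Now let $z=1$, so that $\Gamma=\Lambda$ and $m(U)+\kappa\le n_1:=n+O(1)$. Let $u$ be the number of places in $S(U)$ at which the first alternative of Theorem~\ref{t:local}(iii) fails. Then $u\le4n_1$, and $E$ is $(m(U)-u/4,Cu)$-bounded. For large $p$ we have $a'+\kappa\le n_1-u/8$ in Lemma~\ref{l:abelian}. Hence
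\[
\log s_{p^\kappa}(E)\le\tfrac18n_1^2\log p-\tfrac1{64}un_1\log p+Cun_1+O(n).
\]
If $\log p\ge64C$, the two middle terms have non-positive sum. So $\rho^+(G)\le\gamma_p$. Together with (a), which is proved next, this gives (c).
\end{proof}

\subsection{A lower bound on the number of lattices.}
Let $(k,\pfr_0,\bbg)$ be as in Section~\ref{ss:lattices}, and let $\pcal=\prod_{\pfr\ne\pfr_0}P_\pfr$ be an open product of parahoric subgroups. Let $T$ be a finite set of places at which $\bbg$ splits and $P_\pfr$ is hyper-special. For $\pfr\in T$, let $Z_\pfr=\mathbf Z(k_\pfr)$ and choose an integer $j_\pfr\ge1$. Put
\[
U=\prod_{\pfr\in T}Z_\pfr\,(P_\pfr)_{j_\pfr}\times\prod_{\pfr\notin T}P_\pfr,
\]
and define $U'$ in the same way with $2j_\pfr$ in place of $j_\pfr$. Then $U/U'\simeq\bbf_p^a$, where $a=d\sum_Tj_\pfr f_\pfr$. By~\eqref{e:covol},
\begin{equation}\label{e:cheap}
v(\Lambda_U)\le a-\sum_{\pfr\in T}\log_p|Z_\pfr|+v(\Lambda_\pcal).
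\end{equation}
The next lemma is a version of the orbit count in \cite[Section 5.4]{SG} which is uniform in $k$.

\begin{lem}\label{l:orbit}
An $\Aut(G)$-orbit contains at most $6|\Aut k|\,p^{6da}$ of the lattices $\Lambda_H$ with $U'\le H\le U$.
\end{lem}
\begin{proof}
By (L3), those lying in one orbit form at most $6|\Aut k|$ classes under conjugation by $\overline\bbg(k)$. Suppose that $g\in\overline\bbg(k)$ conjugates $\Lambda_H$ to $\Lambda_{H'}$, and hence $H$ to $H'$.

Fix $\pfr\in T$, with uniformizer $\varpi$, and write $j=j_\pfr$. Then $g(P_\pfr)_{2j}g^{-1}\subseteq P_\pfr$. Use the Cartan decomposition of $g$ and test this inclusion on the root groups. We find that $\varpi^{2j}\Ad(g)^{\pm1}$ are integral matrices. So $\Ad(g)$ modulo $\varpi^{4j}$ determines $g$ up to right multiplication by an element of level $2j$. Such an element acts trivially on $P_\pfr/(P_\pfr)_{2j}$. Thus, given $H$, these residues for $\pfr\in T$ determine $H'$. There are at most $\prod_Tq_\pfr^{6j_\pfr d^2}=p^{6da}$ choices for them.
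\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lattices}(a)]
Let $0\le\eta\le1/8$. Suppose that for every large $n$ the above data can be chosen so that
\begin{equation}\label{e:target}
a=3n/4+O(1),\qquad v(\Lambda_U)\le a-\eta n+O(1),\qquad\log|\Aut k|=O(n).
\end{equation}
The subspaces of $U/U'$ of codimension $(1/4+\eta)n-O(1)$ give lattices of covolume at most $x$. By Lemma~\ref{l:orbit},
\[
\rho^-(G)\ge\frac{(1/4+\eta)(1/2-\eta)}{\log p}\ge(1+\eta)\gamma_p.
\]

Let $\bbf_q$ be the residue field of $K$, with $q=p^f$. Fix a dense global subfield $k_1\supseteq\bbf_q$ of $K$ over which $\bbg_0$ has a model $\bbg$ (see \cite[Section 4.9]{SG}). With $k=k_1$ and $T$ a single place, \eqref{e:target} holds for $\eta=0$. It remains to obtain some $\eta>0$ when $z>1$.

Choose a uniformizer $t\in k_1$ of $K$. Then $k_1$ is a finite separable extension of $k_0=\bbf_q(t)$. Let $l\supseteq k_1$ be a finite Galois extension of $k_0$ which splits $\bbg$. The positive constants $c_1,c_2,c_3$ below depend only on these choices. Let $e$ be a large even multiple of $[l:k_0]$ with $z\mid q^e-1$, and put $Q=q^{e/2}$. By Hensel's lemma there are elements $y_1=t,y_2,\dots$ in the maximal ideal of $K$ with
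\[
y_{i+1}^Q+y_{i+1}=\frac{y_i^Q}{y_i^{Q-1}+1}.
\]
Put $F_i=\bbf_q(y_1,\dots,y_i)$. Over $\bbf_{Q^2}$ this is the tower of Garcia and Stichtenoth~\cite{GS}. They prove that its $i$-th field has degree $Q^{i-1}$ and genus at most $Q^i$. They also prove that the points $t=\alpha$, with $\alpha\in\bbf_{Q^2}$ and $\alpha^Q+\alpha\ne0$, split completely in it. By Chebotarev's theorem, there is therefore a set $T_0$ of at least $c_1Q^2/e$ places of $k_0$, of degree $e$, which split completely in $l$ and in every $F_i$.

Let $k=k_1F_i\subseteq K$, and let $\pfr_0$ be the induced place. The degree $d_i=[k:k_0]$ lies between $Q^{i-1}$ and $[k_1:k_0]Q^{i-1}$. Castelnuovo's inequality gives $g_k\le c_2Qd_i$. We can choose $P_\pfr$ hyper-special except above a fixed finite set of places of $k_0$. We always have $\mu(P_\pfr)\ge q_\pfr^{-d}$, and at hyper-special places $\mu(P_\pfr)\ge(1-q_\pfr^{-2})^d$. Since $\zeta_k(2)\le\zeta_{k_0}(2)^{d_i}$, formula~\eqref{e:covol} gives
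\[
v(\Lambda_\pcal)\le c_3Qd_i.
\]
Let $T$ consist of the $d_i|T_0|$ places of $k$ above $T_0$. At each of them $\bbg$ splits and $|Z_\pfr|=z$. Fix $e$ so large that $|T_0|\log_pz\ge c_3Q+1$. Then~\eqref{e:cheap} gives $v(\Lambda_U)\le a-d_i$, for any choice of the $j_\pfr$.

Given a large $n$, take the largest $i$ with $d\cdot ef\cdot d_i|T_0|\le3n/4$. The ratios $d_{i+1}/d_i$ are bounded, so $d_i\ge\eta n$ for a fixed $\eta\in(0,1/8]$. Put $j_\pfr=1$ at all places of $T$ but one, and choose the last $j_\pfr$ so that $a=3n/4+O(1)$. Finally, $|\Aut k|$ is polynomially bounded in $g_k=O(n)$ \cite{Sti}. So~\eqref{e:target} holds.
\end{proof}

\begin{remark}
The error term in Theorem~\ref{t:lattices}(b) has the right order. Let $K=\bbf_p((t))$, let $\bbg_0$ be split, and let $z>1$. We can take $k_1=l=k_0$ and $e\le2z$. For large $p$ we then have $|T_0|\ge Q^2/2e$ and $v(\Lambda_\pcal)\le CQd_i\le\frac12|T|\log_pz$. Take all $j_\pfr=1$ and $n=4a/3$. Along this sequence of $n$, \eqref{e:target} holds with $\eta=3\log_pz/(8de)$. Hence $\rho^+(G)\ge(1+c/\log p)\gamma_p$, where $c>0$ depends only on the type.
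\end{remark}

\end{document}
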